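# Extremal solutions of the Gelfand problem with several singular points in a convex domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u^*$ be the extremal solution of
$$-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .$$
Brezis asked whether an unbounded extremal solution in a convex domain has only one singular point. We show that the answer is negative for the exponential nonlinearity: in every sufficiently large dimension there is a smooth uniformly convex domain for which the singular set of $u^*$ is disconnected. The main step is a counterexample, in dimension 26, to the Brunn–Minkowski inequality for the extremal parameter.

## 1. Introduction

This paper concerns the Gelfand problem
$$
\left\{\begin{aligned}-\Delta u&=\lambda e^u&&\text{in }\Omega\\ u&=0&&\text{on }\partial\Omega,\end{aligned}\right.\tag{1.1}
$$
where $\Omega\subset\mathbb R^N$ is a smooth bounded domain and $\lambda>0$. The following facts are classical.

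**Theorem 1.1** ([4, 8, 13, 14]). *There is $\lambda^*=\lambda^*(\Omega)\in(0,\infty)$ such that (1.1) has a minimal smooth solution $u_\lambda$ for $\lambda<\lambda^*$ and no solution for $\lambda>\lambda^*$. The function $u_\lambda$ increases with $\lambda$ and satisfies*
$$\int_\Omega|\nabla\varphi|^2>\lambda\int_\Omega e^{u_\lambda}\varphi^2\qquad\forall\,\varphi\in H^1_0(\Omega)\setminus\{0\}.\tag{1.2}$$
*The extremal solution $u^*=\lim_{\lambda\nearrow\lambda^*}u_\lambda$ is the only weak solution for $\lambda=\lambda^*$. If it is bounded, the first Dirichlet eigenvalue of $-\Delta-\lambda^*e^{u^*}$ is zero.*

We write $\Sigma(u^*)$ for the set of points in every neighborhood of which $u^*$ is unbounded. This set is empty if $N\le9$; see [8, 14], and [7] for general convex nonlinearities. In a ball of dimension $N\ge10$ it is the center [12]. It remains a single point for small perturbations of the ball when $N\ge 11$ [9].

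Brezis and Vázquez [5, Problem 5] and Brezis [3, Open Problem 6.2] asked whether an unbounded extremal solution blows up at just one point when $\Omega$ is convex. The question is related to a theorem of Cabré and Chanillo [6], by which stable solutions in uniformly convex planar domains have a single critical point.

Recently Wang, Wei, Wu and Yang [16] obtained any finite number of singular points in dimensions $N\ge10$. Their nonlinearity is constructed together with the domain, and they leave the question open for (1.1) itself. We prove

**Theorem 1.2.** *There is $N_0$ such that for every $N\ge N_0$ there exists a smooth, bounded, uniformly convex domain $\Omega\subset\mathbb R^N$ for which the singular set $\Sigma(u^*)$ of the extremal solution of (1.1) is nonempty and disconnected. In particular $u^*$ blows up at more than one point.*

With the nonlinearity fixed, the singular points have to be produced by the shape of $\Omega$ alone. In a long domain one expects them near the cross sections with the smallest extremal parameter. This leads us to study how $\lambda^*$ behaves under Minkowski addition.

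For a bounded open convex set $K$, let $\lambda^*(K)$ be the supremum of the $\lambda$ for which (1.1) has a solution in $H^1_0(K)\cap L^\infty(K)$. Such a solution exists as soon as there is a bounded nonnegative supersolution. Hence $\lambda^*$ is nonincreasing under inclusion. It is also homogeneous of degree $-2$, and therefore continuous for the Hausdorff distance.

The first Dirichlet eigenvalue [2] and the torsional rigidity [1] satisfy Brunn–Minkowski inequalities. The analogous inequality here would be the concavity of $K\mapsto\lambda^*(K)^{-1/2}$. It fails, even in its weakest form.

**Theorem 1.3.** *There are bounded open convex sets $K_+,K_-\subset\mathbb R^{26}$, symmetric with respect to the coordinate hyperplanes, such that*
$$\lambda^*\Big(\frac{K_++K_-}{2}\Big)>\max\{\lambda^*(K_+),\lambda^*(K_-)\}.$$

The sets $K_\pm$ are slabs whose width is close to the critical one. In this regime (1.1) reduces to a quadratic equation with a convex right hand side, and Theorem 1.3 follows from

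**Proposition 1.4.** *There are $R>0$ and smooth convex functions $W_0,W_+,W_-$ on $\mathbb R^{25}$, even in each variable, with the following properties.*

- a) $W_0\big(\frac{y+y'}2\big)\le\frac12\big(W_+(y)+W_-(y')\big)$ *for all $y,y'$.*
- b) *Some smooth function $a$ satisfies $-\Delta a>a^2-W_0$ in $\overline B_R$.*
- c) *Neither of the inequalities $-\Delta a\ge a^2-W_\pm$ has a distributional solution $a\in L^2_{loc}(B_R)$.*

We obtain these functions by perturbing a solution which is at a turning point and, at the same time, almost singular. A perturbation of amplitude $\theta$ in a small ball $B_t$ can be made convex at a cost of order $\theta^2t^{17}$. Because the solution is almost singular, the perturbation moves the solvability threshold in the opposite direction by at least $c\,\theta^2t^{16}$.

Several techniques come from earlier work.

- Perturbing a quadratic problem at a turning point on a small ball, and transferring the result to a thin domain, is the method used in [16] to produce bounded solutions with several maxima. Here the solvability threshold itself must be non-convex, which is why we need almost singular turning points.
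- Slabs of nearly critical width were used by Zhang [18] to obtain non-convex level sets for (1.1).
- We exclude turning points by a pointwise bound and Hardy's inequality, and in Lemma 3.3 we get the bound by crossing with a stable singular solution. Both arguments appear in [10, Section 5] for the bilaplacian; see also [5, 17].
- The auxiliary functions of Section 6 are of the type introduced by Friedman and McLeod [11], combined with Payne's $P$-function [15].

**Remark 1.5.** The number $N_0$ comes from a compactness argument and is not explicit. We do not know what happens for $10\le N<N_0$, and we do not determine the exact number of singular points.

Section 2 collects comparison principles. In Section 3 we construct the almost singular turning points, and in Section 4 we prove Proposition 1.4. Theorem 1.3 is proved in Section 5. In Section 6 we introduce a family of convex domains whose extremal solutions are all singular, and in Section 7 we find among them the domain of Theorem 1.2.

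**Notation.**

- $B_R$ is the ball of radius $R$ centered at the origin, and $f_\pm=\max(\pm f,0)$.
- $c$ and $C$ are positive constants that may change from line to line.
- For $\varphi\ge0$ the quotient $(\Delta\varphi)^2/\varphi$ is set to $0$ where $\varphi=0$.

## 2. Comparison principles

In the first two lemmas $u=u_\lambda$ with $\lambda<\lambda^*(\Omega)$, and $V=\lambda e^u$.

**Lemma 2.1.** *Let $G\subset\Omega$ be open and $Y,v\in C^2(\overline G)$.*

- a) *If $b\ge0$ is bounded, $(-\Delta-V+b)Y\ge0$ in $G$ and $Y\ge0$ on $\partial G$, then $Y\ge0$.*
- b) *If $-\Delta v\ge\lambda e^v$ in $G$ and $v\ge u$ on $\partial G$, then $v\ge u$.*

**Proof.** For a), multiply by $Y_-$ and use (1.2). For b), apply a) to $Y=v-u$, using the convexity of the exponential. ∎

With a strict supersolution, the boundary condition can be replaced by smallness in $L^2$.

**Lemma 2.2.** *Let $N\ge3$ and $\lambda\le\bar\lambda$. Let $G\subset\mathbb R^N$ be open, and let $U\in C^2(\overline\Omega\cap G)$ satisfy $0\le U\le m$ and $-\Delta U\ge\bar\lambda e^U+\kappa$ with $\kappa>0$. Set $w=(u-U)_+$ in $\Omega\cap G$ and $w=0$ in $G\setminus\Omega$. Then*
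$$\int|\nabla(w\eta)|^2+\int w\eta^2\le C\int w^2|\nabla\eta|^2\qquad\forall\,\eta\in C_0^\infty(G).\tag{2.1}$$
*Moreover, if $B_{2r}(X)\subset G$ and $\int_{B_{2r}(X)}w^2\le\varepsilon_0$, then $w=0$ in $B_r(X)$. Here $C$ and $\varepsilon_0>0$ depend only on $N,\bar\lambda,m,\kappa,r$.*

**Proof.** Where $w>0$ we have, for a small $\delta>0$,
$$-\Delta w\le V(1-e^{-w})-\kappa\le(1-\delta)Vw-\kappa/2 .$$
The second inequality holds for $w\ge1$ if $\delta\le1/e$, and for $w\le1$ if $\delta\bar\lambda e^{m+1}\le\kappa/2$. Multiplying by $w\eta^2$ and applying (1.2) to $w\eta$ gives (2.1).

Let $r_k=(1+2^{-k})r$ and $Y_k=\int_{B_{r_k}(X)}w^2$. By (2.1) and Sobolev's inequality, on $B_{r_{k+1}}(X)$ we have
$$\|w\|_1\le C4^kY_k,\qquad\|w\|_{2N/(N-2)}\le C2^kY_k^{1/2}.$$
Interpolation gives $Y_{k+1}\le C^{k+1}Y_k^{1+2/(N+2)}$. As in De Giorgi's iteration, $Y_k\to0$ if $Y_0$ is small. ∎

**Lemma 2.3.** *Let $K$ and $G$ be bounded open convex sets, and let $0\le\varphi\in C_0^\infty(G)$ with $\int\varphi=1$. Then*
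$$\lambda^*(K\times G)\le\lambda^*(K)+\kappa,\qquad\text{where }\kappa^2=\int(\Delta\varphi)^2/\varphi .$$

**Proof.** Let $u$ be a bounded solution in $K\times G$ with $\lambda>\kappa$, and put $\bar u=\int_Gu\varphi$. Since $u^2\le e^u$ and $\int_Ge^u\varphi\ge1$,
$$\int_Gu|\Delta\varphi|\le\kappa\Big(\int_Gu^2\varphi\Big)^{1/2}\le\kappa\int_Ge^u\varphi .$$
Jensen's inequality then gives $-\Delta\bar u\ge(\lambda-\kappa)e^{\bar u}$ in $K$. ∎

## 3. Turning points of a quadratic equation

Let $Q(y)=\sum_{i=1}^dq_iy_i^2$ with $q_i\ge0$. We write $Q>0$ if all $q_i>0$, and $r=|y|$. For $\mu\ge-1$ consider
$$-\Delta a=a^2+\mu-Q\quad\text{in }\mathbb R^d.\tag{3.1}$$
By a *solution* we mean a smooth function such that $a+\sqrt Q$ is bounded. Its derivatives then grow at most polynomially. It is *stable* if $L=-\Delta-2a$ is nonnegative on $C_0^\infty(\mathbb R^d)$.

If $Q>0$, the operator $L$ has discrete spectrum. Its first eigenvalue $\nu(a)$ is simple and has a positive eigenfunction. We call $a$ a *turning point* if $\nu(a)=0$.

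Two facts will be used repeatedly.

First, if $Q>0$, a continuous $h\ge0$ of polynomial growth with $Lh\le0$ decays exponentially. To see this, compare $h$ with $Ce^{-r}+\delta\sum\cosh y_i$ outside a large ball and let $\delta\to0$. Such an $h$ is thus admissible in the stability inequality.

Second, if $a\in L^2_{loc}$ satisfies $-\Delta a\ge a^2-W$ in an open set, then for every $\varphi\ge0$ that is smooth and compactly supported there,
$$I(W,\varphi):=\int W\varphi+\int\frac{(\Delta\varphi)^2}{4\varphi}\ge0.\tag{3.2}$$
This follows from $a^2\varphi+a\Delta\varphi\ge-(\Delta\varphi)^2/(4\varphi)$. In particular $\mu$ is bounded above in (3.1) when the $q_i$ are bounded.

**Lemma 3.1.**

- a) *If $Q>0$, there is at most one stable solution for each $\mu$. Hence it is even in each variable, and radial if $Q$ is.*
- b) *Let $a_j$ be stable solutions for $Q_j>0$, with $Q_j\to Q$ and $a_j\le M$. Then a subsequence converges in $C^2_{loc}$ to a stable solution $a$ for $Q$. If $Q>0$, then $\nu(a_j)\to\nu(a)$.*
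- c) *If $Q>0$ has no turning point, then for every $M\ge0$ there is a stable solution with $\sup a=M$.*
- d) *Let $a^*$ be a turning point for $Q>0$. Then $a\le a^*$ for every stable solution $a$ for $Q$, whatever $\mu$ is. The same holds for stable solutions on $\mathbb R^{d+1}$, with $Q$ and $a^*$ independent of $y_{d+1}$.*

For $d=0$, statement d) is to be read with $a^*=0$, the turning point of $0=a^2+\mu$.

**Proof.** a) If $a$ is stable and $b$ is another solution, then $h=(a-b)_+$ satisfies $Lh\le-h^2$. Stability gives $\int h^3\le0$.

b) Put $k=1+\sum q_i$ and $\omega=\sqrt{Q+k}$, so that $0\le\Delta\omega\le k+\mu$. The bounded function $w=a+\omega$ solves
$$-\Delta w+2\omega w=w^2+g,\qquad g=k+\mu-\Delta\omega\in[0,k+\mu].\tag{3.3}$$
The maximum principle gives $w\ge0$, that is,
$$a\ge-\omega.\tag{3.4}$$
Suppose $a\le M$ with $M\ge0$. Where $\omega\le M+1$ we have $w\le2M+1$. Elsewhere $-\Delta w+w\le g$, because (3.3) can be written $-\Delta w+(\omega-a)w=g$. Hence $w\le\max(2M+1,k+\mu)$.

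This bound and elliptic estimates give the convergence. If $Q>0$ it also gives $a_j\le C-cr$, so the first eigenvalues converge.

c) For $\mu=-1$, the functions $-\omega\le-\sqrt{Q+1}$ are a subsolution and a supersolution. So there is a negative solution, and it has $\nu>0$.

The operator $(-\Delta+2\omega)^{-1}$ is compact on bounded continuous functions. By (3.3) and the implicit function theorem, the solution continues in $\mu$ as long as $\nu>0$. This gives a continuous branch on a maximal interval $[-1,\mu^*)$, with $\mu^*<\infty$. If $\sup a$ stayed bounded along the branch, b) would give a stable solution for $\mu^*$, with $\nu=0$ by maximality. So $\sup a$ takes every value $M\ge0$.

d) It suffices to treat $\mathbb R^{d+1}$. Let $\mu^*$ and $\phi$ be the parameter and the first eigenfunction of $a^*$. The function $h=a-a^*$ is bounded and
$$-\Delta h-2a^*h=h^2+\mu-\mu^* .$$
So $\bar h(y_{d+1})=\int h\phi\,dy$ is bounded and $-\bar h''\ge(\mu-\mu^*)\int\phi$. This forces $\mu\le\mu^*$, and therefore $Lh_+\le-h_+^2$.

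By the barrier above, $h_+$ decays exponentially in $(y_1,\dots,y_d)$, uniformly in $y_{d+1}$. Testing stability with $h_+\eta(y_{d+1}/R)$ gives $\int h_+^3\eta^2\le C/R$. Hence $h_+=0$. ∎

On smooth functions that are even in each variable, let $\mathcal D_i=-y_i^{-1}\partial_i$. These operators commute and preserve this class. Put
$$J_i=\mathcal D_ia,\qquad P_{ij}=\mathcal D_i\mathcal D_ja,\qquad T_{ijk}=\mathcal D_i\mathcal D_j\mathcal D_ka,$$
$$L_i=L+2\mathcal D_i,\qquad L_{ij}=L_i+2\mathcal D_j,\qquad L_{ijk}=L_{ij}+2\mathcal D_k .$$
Applying the $\mathcal D_i$ to (3.1) gives
$$L_iJ_i=2q_i,\qquad L_{ij}P_{ij}=2J_iJ_j,\qquad L_{ijk}T_{ijk}=2(J_iP_{jk}+J_jP_{ik}+J_kP_{ij}).\tag{3.5}$$

**Lemma 3.2.** *Let $Q>0$, let $a$ be stable, and put $\vartheta=\min q_i/\max q_i$. Then for all indices*
$$J_i>0,\quad P_{ij}\ge0,\quad T_{ijk}\ge0,\quad J_i\ge\vartheta J_j,\quad P_{ik}\ge\vartheta P_{jk}.$$
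*In particular $a$ and the $J_i$ are nonincreasing along rays, and $\sup a=a(0)$.*

**Proof.** Let $L_\alpha=L+2\sum\alpha_i\mathcal D_i$, where $\alpha\neq0$ is a multi-index. We claim that $L_\alpha f\ge0$ implies $f\ge0$ for smooth even $f$ of polynomial growth.

Indeed, where $h=|y^\alpha|f_-$ is positive,
$$Lh=-|y^\alpha|L_\alpha f-\sum\alpha_i(\alpha_i-1)y_i^{-2}h\le0 .$$
By stability, $h$ is a multiple of the first eigenfunction. Since $h$ vanishes on a hyperplane, $h=0$. The same proof works in a ball if $f\ge0$ on its boundary.

The claim and (3.5) give in turn $J_i\ge0$, $P_{ij}\ge0$ and $T_{ijk}\ge0$. At a zero of $J_i$ we would have $L_iJ_i\le0$, so $J_i>0$. The last two inequalities follow from the claim and
$$L_{ij}(J_i-\vartheta J_j)=2(q_i-\vartheta q_j)+2(1-\vartheta)P_{ij},$$
$$L_{ijk}(P_{ik}-\vartheta P_{jk})=2J_k(J_i-\vartheta J_j)+2(1-\vartheta)T_{ijk}.\qquad∎$$

**Lemma 3.3.** *Let $d=25$. There are forms $Q_j\to\bar Q>0$ with turning points $a_j$ such that $a_j(0)\to\infty$.*

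**Proof.** Let $\mathcal R_d$ be the set of positive forms on $\mathbb R^d$ that have a turning point.

Let $Q\in\mathcal R_d$, with turning point $a^*$. Then all forms near $Q$ belong to $\mathcal R_d$, and $Q+qy_{d+1}^2\in\mathcal R_{d+1}$ for small $q>0$. Otherwise Lemma 3.1 c) would give, for a sequence of such forms converging to $Q$, stable solutions with $a(0)=\sup a=|a^*(0)|+1$. Their limit would contradict Lemma 3.1 d). By induction from $d=0$, every $\mathcal R_d$ is open and nonempty.

Next we show that $|y|^2\notin\mathcal R_{25}$. The function $a_s=42/r^2$ solves $-\Delta a_s=a_s^2$, and $84<23^2/4$. By Hardy's inequality it suffices to prove that every stable solution $a$ for $Q=|y|^2$ satisfies $a\le a_s$.

Suppose not. The radial function $h=a-a_s$ satisfies
$$-\Delta h=(a+a_s)h+\mu-r^2,$$
and $\{h>0\}$ has a component $\{r_1<r<r_2\}$ with $0<r_1<r_2<\infty$.

- If $r_1^2\ge\mu$, then $-\Delta h<2ah$ in this annulus, which contradicts the stability of $a$.
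- If $r_1^2<\mu$, then $v=h_-\in H^1_0(B_{r_1})\setminus\{0\}$ satisfies $-\Delta v<2a_sv$ where it is positive. This contradicts Hardy's inequality.

Finally, join a form of $\mathcal R_{25}$ to $|y|^2$ by a segment. Let $\bar Q$ be the first point of the segment outside $\mathcal R_{25}$, and let $Q_j\in\mathcal R_{25}$ tend to $\bar Q$. If $a_j(0)$ had a bounded subsequence, Lemma 3.1 b) would give a turning point for $\bar Q$. ∎

The form $\bar Q$ may be very eccentric. Near the origin, however, the solutions obey the same kind of bound as radial ones.

**Lemma 3.4.** *Let $d=25$ and let $Q$ vary in a compact set of positive forms. There are $C$ and $r_0\in(0,1)$ such that every stable solution satisfies*
$$-C\le a\le C/r^2\ \text{ in }B_2,\qquad 2a\le102/r^2\ \text{ in }B_{r_0}.$$

**Proof.** The lower bound is (3.4). Since $-\Delta f=\sum_k(\mathcal D_kf-y_k^2\mathcal D_k^2f)$, equations (3.1) and (3.5) and Lemma 3.2 give, for all $i,j$,
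$$\sum_kJ_k=a^2+\mu-Q+\sum_ky_k^2P_{kk},\tag{3.6}$$
$$2aJ_j\le\sum_kP_{jk}+2P_{jj}\le CP_{ij}.\tag{3.7}$$

Suppose that in a ball centered at the origin
$$AJ_k\ge a^2-C\quad\text{for all }k.\tag{3.8}$$
Then $-\partial_ra\ge r(a^2-C)/A$. Integrating along rays gives $a\le\sqrt C+2A/r^2$ in that ball.

By (3.6) and Lemma 3.2, (3.8) holds in $B_2$ for some $A$. This proves $a\le C/r^2$. For $|y|=1$, Lemma 3.2 also gives $cJ_j(y)\le a(y/2)-a(y)$. Hence $J_j\le C$ on $\partial B_1$.

In $B_1$ we have $J_j\le C(1+P_{ij})$. This follows from (3.7) where $a\ge1$, and from (3.6) where $a\le1$. Since $L_{ij}J_j=2q_j+2P_{ij}$, for small $\delta>0$ we get from (3.7)
$$L_{ij}\big(J_j^{1-\delta}\big)\ge J_j^{-\delta}\big[(1-\delta)(2q_j+2P_{ij})-2\delta aJ_j\big]\ge J_j^{-\delta}(q_j+P_{ij})\ge c\quad\text{in }B_1.$$
On the other hand $L_{ij}(J_i-J_j)=2(q_i-q_j)$, and $J_i-J_j\le CJ_j^{1-\delta}$ on $\partial B_1$. The maximum principle from the proof of Lemma 3.2 yields
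$$J_i\le J_j+CJ_j^{1-\delta}\le\tfrac{101}{100}J_j+C\quad\text{in }B_1 .$$
By (3.6), inequality (3.8) holds in $B_1$ with $A=101/4$. Thus $2a\le101/r^2+C$, which gives the second bound. ∎

## 4. Proof of Proposition 1.4

Let $a=a_j$ be one of the turning points of Lemma 3.3. Denote its data by $Q,\mu$, and put $M=a(0)$ and $\sigma=M^{-1/2}$. Let $\phi>0$ solve $L\phi=0$, normalized by $\phi(r_0e_1)=1$. Here $r_0$ has been decreased so that $50+2ar^2\ge1$ in $B_{r_0}$. The maximum principle holds for $L$ in bounded domains, because $\phi>0$.

Fix a radial $\psi\in C_0^\infty(B_1)$ with $0\le\psi\le1$ and $\psi=1$ in $B_{1/2}$, and write $\psi_t(y)=\psi(y/t)$. We assume $\sigma<t<r_0/6$. Constants in this section do not depend on $j$, $t$, or the parameter $\theta$ introduced below.

**Step 1.** *We have*
$$c\le\phi\le Cr^{-6}\ \text{ in }B_{r_0},\qquad\phi\ge cM^{3/2}\ \text{ in }B_\sigma.\tag{4.1}$$

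By Lemma 3.4 and Harnack's inequality, $c\le\phi\le C$ on $\partial B_{r_0}$. In $B_{r_0}$ we have $-\Delta\phi+C\phi\ge0$ and
$$L(r^{-6})=(102r^{-2}-2a)r^{-6}\ge0 .$$
This gives the first pair of bounds.

Choose a constant $A\ge1$ with $A^2\ge3|\mu|$ and $a\le A$ on $\partial B_{r_0}$. Where $a>A$,
$$L(a^{3/2})\le\tfrac12a^{1/2}(3\mu-a^2)\le0 .$$
Hence $a^{3/2}\le C\phi$ there, and $\phi(0)\ge cM^{3/2}$. Since $|a|\le M$ in $B_{2\sigma}$ for large $M$, Harnack's inequality extends this bound to $B_\sigma$.

**Step 2.** *There is $0\le\chi\in C_0^\infty(B_{r_0})$ such that, for all $\varepsilon>0$,*
$$\int\chi\le C,\qquad\int\psi_t\chi\ge ct^8,\qquad\varepsilon^2\int\frac{(L\chi)^2}{\phi+\varepsilon\chi}\le C\varepsilon^2+C\varepsilon M^{-1/2}.\tag{4.2}$$

Let $\mathcal G$ be the inverse of $L$ in $B_{r_0}$ with Dirichlet conditions. It is symmetric and preserves positivity. Since $-2a\le C$, comparison with $-\Delta+C$ in $B_{2s}$ gives
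$$\mathcal G\psi_s\ge cs^2\quad\text{in }\overline B_s,\qquad 0<s<r_0/2.\tag{4.3}$$
Let $f=\kappa\psi_\sigma$, with $\kappa$ chosen so that $\int f\phi=1$, and put $\chi_0=\mathcal Gf$. By (4.1), $\kappa\sigma^{25}\le CM^{-3/2}$. So (4.3) gives
$$\int f^2/\chi_0\le C\kappa\sigma^{23}\le CM^{-1/2}.$$

Because $L(-r^2)=50+2ar^2\ge1$, we have $\mathcal G1\le C\phi-r^2$. Hence $\int\chi_0=\int f\,\mathcal G1\le C$.

By (4.1) and (4.3), $\mathcal G\psi_t\ge ct^8\phi$ on $\partial B_t$, and therefore in $B_t$. Hence $\int\psi_t\chi_0=\int f\,\mathcal G\psi_t\ge ct^8$.

Let $\chi$ be the product of $\chi_0$ with a fixed cut-off function, equal to $1$ in $B_{r_0/3}$ and supported in $B_{2r_0/3}$. By interior estimates, $L\chi-f$ is bounded. It is supported in $\{r_0/3\le r\le2r_0/3\}$, where $\phi\ge c$. This proves (4.2).

**Step 3.** *Construction of $W_0$ and $W_\pm$.*

Let $p=C_0t^{-2}\psi_{2t}$, and let a bar denote the mean with respect to $\phi\,dy$. By (4.1),
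$$\bar\psi_t\le Ct^{19},\qquad\bar p+\int p\phi\le Ct^{17}.$$
For $\theta>0$ define
$$W_0=Q-\mu,\qquad W_\pm=W_0\mp\theta(\psi_t-\bar\psi_t)+\theta^2(p\pm2\bar p).$$
These functions are even in each variable, and they are convex if $\theta\le ct^2$. Moreover
$$\frac{W_+(y+v)+W_-(y-v)}2-W_0(y)=Q(v)-\frac\theta2\big(\psi_t(y+v)-\psi_t(y-v)\big)+\frac{\theta^2}2\big(p(y+v)+p(y-v)\big).$$
If neither of the points $y\pm v$ lies in $B_t$, the right hand side is nonnegative. Otherwise it is at least $c|v|^2-C\theta|v|/t+\frac12C_0\theta^2t^{-2}$. We fix $C_0$ so large that this is nonnegative too. Then a) holds.

Since $\Delta a+a^2=W_0$, an integration by parts shows that, for $\varphi=\phi+\varepsilon\chi$ with $\varepsilon\ge0$,
$$I(W,\varphi)=\int(W-W_0)\varphi+\int\frac{(L\varphi)^2}{4\varphi}.$$
In particular
$$I(W_-,\phi)=-\theta^2\int p\phi<0 .$$
For small $t$, (4.2) gives
$$I(W_+,\phi+\varepsilon\chi)\le C\theta^2t^{17}-c_1\varepsilon\theta t^8+C\varepsilon\theta^2t^{-2}+C_1\varepsilon^2+C\varepsilon M^{-1/2}.$$
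With $\varepsilon=c_1\theta t^8/(2C_1)$, the right hand side is at most
$$-c\theta^2t^{16}+C\theta^2t^{17}+C\theta^3t^6+C\theta M^{-1/2}.$$
This is negative if we choose first $t$ small, then $\theta$ small, and finally $j$ large.

The function $\phi$ decays exponentially, and $|\nabla\phi|\le C(1+r)\phi$ by Harnack's inequality and gradient estimates. So both values of $I$ remain negative when the test functions are multiplied by $\psi_R^4$ with $R$ large. They also remain negative when a small positive constant is added to $W_0$, $W_+$ and $W_-$. After this addition a) still holds, b) holds with the function $a$, and c) follows from (3.2). ∎

## 5. Failure of the Brunn–Minkowski inequality: proof of Theorem 1.3

Let $k>0$ solve $k\tanh k=1$. For $|\xi|\le1$ put
$$U=2\log\frac{\cosh k}{\cosh k\xi},\qquad\lambda_0=\frac{2k^2}{\cosh^2k},\qquad V_0=\lambda_0e^U,\qquad\Phi=1-k\xi\tanh k\xi .$$
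Then $-U''=V_0$ and $-\Phi''=V_0\Phi$. Both $U$ and $\Phi$ are positive in $(-1,1)$, with simple zeros at $\pm1$. Define
$$A_1=\int\Phi^2,\qquad A_2=\frac12\int V_0\Phi^3,\qquad A_3=2\int V_0\Phi .$$
Let $W$ be one of the functions of Proposition 1.4, and set $w=A_1^2W/(A_2A_3)$. The substitution $\alpha=A_1a/A_2$ turns $-\Delta a\ge a^2-W$ into
$$-A_1\Delta\alpha\ge A_2\alpha^2-A_3w.\tag{5.1}$$

For small $\varepsilon>0$ let $h=1-\varepsilon^4w$ and
$$K(W)=\{(x,Y)\in\mathbb R\times\mathbb R^{25}:\ |\varepsilon Y|<R,\ |x|<h(\varepsilon Y)\}.$$
These sets are convex and have the required symmetries. By Proposition 1.4 a),
$$\tfrac12\big(K(W_+)+K(W_-)\big)\subset K(W_0).$$
It is therefore enough to show that $\lambda^*(K(W_\pm))\le\lambda_0<\lambda^*(K(W_0))$ for small $\varepsilon$.

In the variables $y=\varepsilon Y$ and $\xi=x/h(y)$ the Laplacian becomes
$$h^{-2}\partial_\xi^2+\varepsilon^2\Delta_y+\varepsilon^6\mathcal P .$$
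Here $\mathcal P$ is a second order operator whose coefficients are bounded in $C^2$, uniformly in $\varepsilon$.

**Step 1.** *$\lambda^*(K(W_0))>\lambda_0$.*

By Proposition 1.4 b), some smooth $\alpha$ satisfies (5.1) strictly in $\overline B_R$. Thus
$$\beta=\frac{-A_1\Delta\alpha-A_2\alpha^2+A_3w}{\int\Phi}>0 .$$
By the Fredholm alternative there is a smooth $u_2(\xi,y)$, vanishing at $\xi=\pm1$, with
$$-\partial_\xi^2u_2-V_0u_2=\beta+\Phi\Delta\alpha+\tfrac12V_0\alpha^2\Phi^2-2wV_0 .$$
For small $\varepsilon$ the function $u=U+\varepsilon^2\alpha\Phi+\varepsilon^4u_2$ is nonnegative, and
$$-\Delta u-\lambda_0e^u=\varepsilon^4\beta+O(\varepsilon^6).$$
So $u$ is a supersolution for some $\lambda>\lambda_0$.

**Step 2.** *$\lambda^*(K(W_\pm))\le\lambda_0$.*

Suppose that, along a sequence $\varepsilon\to0$, problem (1.1) has a bounded solution $u$ in $K(W)$ with $\lambda=\lambda_0$, where $W=W_+$ or $W=W_-$. Put $v=u-U(\xi)$ and $E(v)=e^v-1-v$. Since $v\ge-\max U$,
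$$E(v)\ge c(v^2+|v|^3).$$

Let $\varphi\in C_0^\infty(B_R)$, let $\Theta(\xi)$ be smooth with $\Theta(\pm1)=0$, and put $g=-\Theta''-V_0\Theta$. We multiply the equation by $\Theta\varphi$ and integrate with respect to $d\xi\,dy$:
$$
\begin{aligned}\int V_0E(v)\Theta\varphi={}&\int(h^{-2}-1)V_0(1+v)\Theta\varphi+\int h^{-2}vg\varphi-\varepsilon^2\int v\Theta\Delta\varphi\\&+O(\varepsilon^6)\int u\,\big(|\varphi|+|\nabla\varphi|+|D^2\varphi|\big).\end{aligned}\tag{5.2}
$$

First take $\Theta=\Phi$, so that $g=0$, and $\varphi=\eta^4$ with $\eta$ a cut-off function. Young's inequality gives
$$\varepsilon^2|v|\eta^2\le\delta v^2\eta^4+C_\delta\varepsilon^4,\qquad|v|\eta^2\le|v|^3\Phi\eta^4+\Phi^{-1/2}.$$
It follows that
$$\int E(v)\Phi\eta^4\le C\varepsilon^4,\qquad\int u\eta^2\le C .$$
Along a subsequence, $v/\varepsilon^2$ converges weakly to some $v_0$ in $L^2(\Phi\,d\xi\,dy)$, locally in $y$.

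Next let $g\in C_0^\infty(-1,1)$ satisfy $\int g\Phi=0$. A corresponding $\Theta$ exists, and $|\Theta|\le C\Phi$. Dividing (5.2) by $\varepsilon^2$ gives $\int v_0g\varphi=0$. Hence $v_0=\alpha(y)\Phi(\xi)$ with $\alpha\in L^2_{loc}(B_R)$.

Finally take $\Theta=\Phi$ and $\varphi\ge0$, and divide (5.2) by $\varepsilon^4$. For bounded $b$, the convexity of $E$ gives
$$\varepsilon^{-4}E(v)\ge b\,\varepsilon^{-2}v-b^2/2-o(1)\,(1+\varepsilon^{-2}|v|).$$
We let $\varepsilon\to0$ and then $b\to v_0$, and obtain
$$A_2\int\alpha^2\varphi\le A_3\int w\varphi-A_1\int\alpha\Delta\varphi .$$
This is (5.1), which contradicts Proposition 1.4 c). ∎

## 6. Convex domains with singular extremal solutions

Let $K_\pm$ be given by Theorem 1.3. Put
$$K_\tau=\tfrac{1+\tau}2K_++\tfrac{1-\tau}2K_-,\qquad\mathcal K=\{(x,\tau):|\tau|<1,\ x\in K_\tau\}.$$
The set $\mathcal K$ is open and convex. Fix $\bar\lambda$ with $\lambda^*(K_\pm)<\bar\lambda<\lambda^*(K_0)$. Then choose $\delta\in(0,1/4)$ and a smooth convex domain $K'$ such that
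$$\lambda^*\big((1-2\delta)K_\pm\big)<\bar\lambda<\lambda^*(K'),\qquad\overline K_\tau\subset K'\ \text{ for }|\tau|\le\delta.\tag{6.1}$$
The compact sets
$$Z_\pm=(1-2\delta)\overline K_\pm\times\{1-3\delta\le\pm\tau\le1-2\delta\}$$
lie in $\mathcal K$.

Mollify a high power of the gauge of $\mathcal K$ and add a small multiple of $|x|^2+\tau^2$. This gives a smooth function $\Gamma\ge0$, even in each $x_i$, with
$$D^2\Gamma\ge cI,\qquad\{\Gamma<1\}\subset\mathcal K,\qquad\Gamma<\tfrac12\ \text{ on }Z_\pm .$$
Let $\beta\ge0$ be a smooth convex function with $\beta=0$ on $[-1+\delta,1-\delta]$ and $\beta(\pm1)\ge1$. For $\sigma\in[-1,1]$ put
$$\Gamma_\sigma(x,\tau)=\Gamma(x,\tau)+\beta(\tau-\sigma).$$
Then $\Gamma_\sigma<\frac12$ on $Z_+$ if $\sigma\ge0$, and on $Z_-$ if $\sigma\le0$.

For an integer $D\ge33$ and $T,\ell\ge1$, let $R^2=TD$ and define
$$\rho=\Gamma_\sigma(x,t/\ell)+\frac{|z|^2}{R^2},\qquad\Omega_\sigma=\{(x,t,z)\in\mathbb R^{26}\times\mathbb R\times\mathbb R^D:\rho<1\}.$$
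These are smooth, bounded, uniformly convex domains of dimension $N=27+D$. We write $s=|z|$ and $\tau=t/\ell$. Note that
$$\Omega_1\subset\{t>0\},\qquad\Omega_{-1}\subset\{t<0\}.\tag{6.2}$$
In this section **constants do not depend on $D$, $\ell$, $\sigma$ or $\lambda$.** In $\Omega_\sigma$ we have $c\le\Delta\rho\le C$ and $|\nabla\rho|\le C$.

**Lemma 6.1.** *There are $T$ and $\ell_0$ such that $c\le\lambda^*(\Omega_\sigma)\le\bar\lambda$ for all $\ell\ge\ell_0$.*

**Proof.** The lower bound holds because $\Omega_\sigma$ lies in a slab $\{|x_1|<C\}$.

For one choice of sign, $\Omega_\sigma$ contains $(1-2\delta)K_\pm\times I\times B_{R/2}$, where $I$ is an interval of length $\delta\ell$. We apply Lemma 2.3 with $\varphi=\varphi_1(t)\varphi_2(z)$. Here $\varphi_1$ is a rescaled bump function, and $\varphi_2$ is a multiple of $s^{2-D}g(s/R)$, where $g$ is the fourth power of a fixed bump function supported in $(1/4,1/2)$. Since
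$$\Delta\big(s^{2-D}g(s/R)\big)=s^{2-D}\Big(\frac{g''}{R^2}+\frac{(3-D)g'}{sR}\Big),$$
we get $\kappa\le C\ell^{-2}+CD/R^2=C(\ell^{-2}+T^{-1})$. The upper bound now follows from (6.1). ∎

From now on $T$ is fixed and $\ell\ge\ell_0$. We let $u=u_\lambda$ with $\lambda^*(\Omega_\sigma)/2\le\lambda<\lambda^*(\Omega_\sigma)$, and $V=\lambda e^u$. By minimality, $u$ is radial in $z$.

**Lemma 6.2.** *There is $\delta_2>0$ such that $u\le C$ on $\{\rho\ge1-\delta_2\}$. On $\partial\Omega_\sigma$ we have $\nabla u=-k\nabla\rho$ with $c\le k\le C$. Moreover $J=-u_s/s$ is positive in $\overline\Omega_\sigma$.*

**Proof.** Since $\Delta\rho\le C$, we have $u\ge c(1-\rho)$, and so $k\ge c$.

Let $\xi$ be the signed distance to a hyperplane, and put $G=\Omega_\sigma\cap\{\xi>0\}$. Assume that the reflection of $G$ lies in $\Omega_\sigma$. Assume also that, for some $l\ge1$,
$$\partial_\xi\rho\ge c\,\xi/l^2\quad\text{on }\partial\Omega_\sigma\cap\overline G .$$
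We claim that
$$-\partial_\xi u\ge c\,l^{-2}\xi e^{u/2},\qquad\text{hence}\qquad e^{-u/2}\ge c\,\xi^2/l^2\quad\text{in }G.\tag{6.3}$$

By Lemma 2.1 b), $u$ lies below its reflection in $G$, so $\partial_\xi u\le0$ on $\{\xi=0\}$. Therefore $Y=-\partial_\xi u-\varepsilon\xi e^{u/2}$ is nonnegative on $\partial G$ when $\varepsilon=c/l^2$ with $c$ small. If also $\varepsilon\le\lambda/2$, then
$$(-\Delta-V+\varepsilon e^{u/2})Y=\varepsilon\xi e^{u/2}\Big(\frac V2+\frac{|\nabla u|^2}4-\varepsilon e^{u/2}\Big)\ge0 .$$
Lemma 2.1 a) gives $Y\ge0$, and the claim follows by integrating in $\xi$.

The claim applies to $\xi=\pm x_i$ with $l=1$, and to $\xi=z_1$ with $l=R$. In particular $J>0$.

Let $\tau_+$ be the largest value of $\tau$ on $\{\Gamma_\sigma\le1\}$. It is attained only at $x=0$, where $\partial_\tau\Gamma_\sigma>0$. By compactness in $\sigma$, there is $\delta_1>0$ such that
$$\partial_\tau\Gamma_\sigma\ge c\quad\text{on }\{\Gamma_\sigma\le1,\ \tau\ge\tau_+-2\delta_1\}.$$
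So the claim also applies to $\xi=t-(\tau_+-\delta_1)\ell$ with $l=\ell$. The same holds at the smallest value $\tau_-$.

The variables $(x,\tau,s/R)$ range over a set that does not depend on $D$ or $\ell$. By compactness, there is $\delta_2>0$ such that every point with $1-\delta_2\le\rho\le1$ satisfies $|x|+s/R\ge\delta_2$ or $|\tau-\tau_\pm|\le\delta_1/2$. By (6.3), $u\le C$ at all these points. Since $\Delta\rho\ge c$, comparison in this region gives $u\le C(1-\rho)$. Hence $k\le C$. ∎

**Lemma 6.3.** *We have $V\le CD/s^2$ in $\Omega_\sigma$.*

**Proof.** Let $\mathcal A=\Delta+\frac2s\partial_s$. On functions radial in $z$, this is the Laplacian with $D$ replaced by $D+2$. The function $J$ is smooth up to the axis, and $\mathcal AJ+VJ=0$.

Put $g=|\nabla u|$ and $F=V+g^2/2$. Direct computation gives
$$\Delta F+VF=\tfrac12Vg^2+|D^2u|^2,\qquad\tfrac2sF_s=-2VJ-2\nabla u\cdot\nabla J+2J^2,$$
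$$\nabla u\cdot\nabla F=Vg^2+D^2u(\nabla u,\nabla u).$$

Let $\varepsilon=\min J/F>0$. On the boundary, Lemma 6.2 gives $J=2k/R^2$ and $F\le C$. So $\varepsilon\ge c/D$ if the minimum is attained there.

At an interior minimum we have $J=\varepsilon F$, $\nabla J=\varepsilon\nabla F$ and $\mathcal A(J-\varepsilon F)\ge0$. Therefore
$$0\ge\mathcal AF+VF\ge\big(\tfrac12-3\varepsilon\big)Vg^2+\tfrac12|D^2u|^2-2\varepsilon V^2-2\varepsilon^2g^4 .$$
The Hessian of $u$ has the eigenvalue $-J$ with multiplicity at least $D-1\ge32$. Hence
$$\tfrac14|D^2u|^2\ge8J^2\ge2\varepsilon^2g^4 .$$
Also $|D^2u|^2\ge V^2/N$. We obtain
$$0\ge\big(\tfrac12-3\varepsilon\big)Vg^2+\big(\tfrac1{4N}-2\varepsilon\big)V^2,$$
which forces $\varepsilon\ge1/(8N)$.

In both cases $J\ge cV/D$. This means $\partial_s(e^{-u})\ge c\lambda s/D$, and integration from $s=0$ proves the lemma. ∎

## 7. Proof of Theorem 1.2

Let $C$ be the constant of Lemma 6.3. Fix any $D\ge33$ with $CD<(D-2)^2/4$; this allows every sufficiently large $N=27+D$. From here on constants may depend on $D$, but not on $\ell$ or $\sigma$. Let $u^*_\sigma$ be the extremal solution in $\Omega_\sigma$, extended by zero. By Lemmas 6.1 and 6.3,
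$$\lambda^*(\Omega_\sigma)\,e^{u^*_\sigma}\le CD/s^2,\qquad u^*_\sigma\le C+2|\log s|\qquad\text{in }\Omega_\sigma.\tag{7.1}$$

**Step 1.** *Every $u^*_\sigma$ is unbounded.*

If it were bounded, (7.1) and Hardy's inequality in $z\in\mathbb R^D$ would make the first eigenvalue of the linearized operator positive. This contradicts Theorem 1.1.

**Step 2.** *If $\ell$ is large, every $u^*_\sigma$ is bounded in $\{|t|<1\}$.*

By (6.1), problem (1.1) has a smooth solution $U(x)$ in $K'$ for some parameter larger than $\bar\lambda$. So Lemma 2.2 applies to $w=(u_\lambda-U)_+$ in $G=\{|t|<\delta\ell\}$.

In (2.1) take $\eta=\eta(t)$, equal to $1$ for $|t|\le\delta\ell/2$ and with $|\eta'|\le C/\ell$. Poincaré's inequality in $x_1$ and (7.1) give
$$\int_{\{|t|<\delta\ell/2\}}w^2\le C\ell^{-2}\int_{\Omega_\sigma}(u^*_\sigma)^2\le C/\ell .$$
For large $\ell$, the second part of Lemma 2.2 shows that $w=0$ in every unit ball centered on $\{t=0\}$. Letting $\lambda\nearrow\lambda^*$ gives $u^*_\sigma\le U$ in $\Omega_\sigma\cap\{|t|<1\}$. We fix such an $\ell$.

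**Step 3.** *The sets*
$$S_\pm=\{\sigma\in[-1,1]:\ u^*_\sigma\text{ is unbounded in }\{\pm t>0\}\}$$
*are closed.*

Let $\sigma_j\to\sigma$. Then $\lambda^*(\Omega_{\sigma_j})\to\lambda^*(\Omega_\sigma)$. By (7.1) and the equation, the functions $u^*_{\sigma_j}$ are bounded in $H^1$, and $e^{u^*_{\sigma_j}}$ is dominated by a locally integrable function. So every limit point is a weak solution in $\Omega_\sigma$ for the extremal parameter. By the uniqueness statement in Theorem 1.1, $u^*_{\sigma_j}\to u^*_\sigma$ in $L^2$.

Suppose $\sigma\notin S_+$. By Step 2, $u^*_\sigma\le m$ in $\{t>-1\}$ for some $m$. Choose $A$ and $r\le1/2$ with
$$2NA=\bar\lambda e^{m+2}+1,\qquad4Ar^2\le1 .$$
For a point $X_0\in\{t\ge0\}$, the function
$$U(X)=m+1+A\big(4r^2-|X-X_0|^2\big)$$
satisfies $-\Delta U\ge\bar\lambda e^U+1$ in $B_{2r}(X_0)$. Moreover $(u^*_{\sigma_j}-U)_+\to0$ in $L^2(B_{2r}(X_0))$.

Apply Lemma 2.2 to the minimal solutions in $\Omega_{\sigma_j}$. For large $j$ it gives $u^*_{\sigma_j}\le m+2$ in $B_r(X_0)$. A finite number of such balls covers all the sets $\overline\Omega_{\sigma_j}\cap\{t\ge0\}$, so $\sigma_j\notin S_+$ for large $j$. Thus $S_+$ is closed, and the same argument applies to $S_-$.

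**Conclusion.** By Step 1, $S_+\cup S_-=[-1,1]$. By (6.2), $1\in S_+$ and $-1\in S_-$. Since the interval is connected, there is $\sigma\in S_+\cap S_-$.

For this $\sigma$, the set $\Sigma(u^*_\sigma)$ lies in the interior of $\Omega_\sigma$ by Lemma 6.2. By Step 2 it does not meet $\{|t|<1\}$. It therefore has points in both $\{t\ge1\}$ and $\{t\le-1\}$, and is disconnected. ∎
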